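\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Sharp stability in Liouville's theorem]{The sharp dependence on the dimension in the stability of Liouville's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A classical theorem of P. P. Belinskii and Yu. G. Reshetnyak says that a $K$-quasiconformal mapping of the unit ball in $\R^n$, $n\geq3$, with $K$ close to $1$, is within $C(n)(K-1)$ of the identity after composition with a M\"obius transformation.

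We determine the best bound in this theorem, up to absolute constants, for all $n$ and $K$. It is $\min\{1,\frac{\log n}{n}\log K\}$. The factor $\log n$ disappears if one only asks that distances be almost preserved. The upper bound extends to John domains. The proof replaces normal families by concentration of measure, and all constants are effective.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
By Liouville's theorem, in the form due to F. W. Gehring \cite{Ge} and Yu. G. Reshetnyak, a $1$-quasiconformal mapping of a domain in $\R^n$, $n\geq 3$, is a M\"obius transformation. M. A. Lavrentiev asked whether this statement is stable. In each fixed dimension his question was answered, with the correct order in $K-1$, by P. P. Belinskii and Yu. G. Reshetnyak.

Recall that an embedding $f$ of a domain in $\R^n$ is \emph{$K$-quasiconformal} if $f\in W^{1,n}_{\rm loc}$ and
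$$K^{-1}\|Df\|^n\leq |\det Df|\leq K\min_{|e|=1}|Df\,e|^n\quad\text{a.e.}$$
The inverse is then $K$-quasiconformal too, and the definition extends to $\overline{\R}{}^n=\R^n\cup\{\infty\}$ by M\"obius invariance; see \cite{Va1}. We allow mappings to reverse orientation, and we write $\B$ for the open unit ball of $\R^n$.

\begin{Thm}[\cite{Be,Re}]\label{thm:A}
For each $n\geq3$ there are $K(n)>1$ and $C(n)$ with the following property. If $f:\B\to\R^n$ is $K$-quasiconformal and $K\leq K(n)$, then some M\"obius transformation $T$ satisfies
$$|T(f(x))-x|\leq C(n)(K-1)\quad\text{for all }x\in\B.$$
\end{Thm}

Reshetnyak's monograph \cite{Re} also treats John domains, non-injective mappings and Sobolev norms. For later work on integral forms of stability, see \cite{FZ,Zh}.

The classical theory relies on normal families and leaves the size of $K(n)$ and $C(n)$ undetermined. Finding estimates that are both effective and sharp as $K\to1$ is an old problem for quasiconformal mappings in space; see M. Vuorinen's survey \cite{Vu2}. Explicit bounds for the distortion of distance ratios, tending to $1$ with $K$, were obtained in \cite{Vu1,Se,Pr}. These concern mappings of the whole space, where the rigidity in Liouville's theorem plays no role.

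The study of the dependence on $n$ goes back to G. D. Anderson, M. K. Vamanamurthy and M. Vuorinen \cite{AVV} and to J. V\"ais\"al\"a \cite{Va2}. Recently Y. K. Bian and X. Y. Cui answered two of V\"ais\"al\"a's questions by showing that local quasisymmetry is controlled by $K^{1/(n-1)}$ alone. We shall use the following case of their result, in which the constant is explicit.

\begin{Thm}[{\cite[Theorem 1.2 and Lemma 4.1]{BC}}]\label{thm:B}
There is an absolute constant $A_0\geq1$ such that every $2^{n-1}$-quasiconformal $f:\B\to\R^n$ satisfies
$$\frac{|f(y)-f(x)|}{|f(z)-f(x)|}\leq A_0\max\{t^{1/2},t^2\},\qquad t=\frac{|y-x|}{|z-x|},$$
for all distinct $x,y,z\in\frac12\B$.
\end{Thm}

The bound in Theorem \ref{thm:B} does not say that $f$ is near a M\"obius transformation. To our knowledge, the order of the best constant in Theorem \ref{thm:A} has remained unknown. The aim of this paper is to find it.

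\subsection{Main results}
From now on $n\geq3$ and $K>1$. Let $d_S$ be the chordal metric on $\overline{\R}{}^n$, normalized to have diameter $1$. The modulus of stability in Liouville's theorem is
$$\omega_n(K)=\sup_f\,\inf_T\,\sup_{x\in\B}d_S\big(T(f(x)),x\big),$$
where $f:\B\to\R^n$ is $K$-quasiconformal and $T$ is M\"obius.

\begin{thm}\label{thm:main}
There are absolute constants $c,C,\eps_0>0$ such that, for all $n\geq3$ and $K>1$,
$$c\min\Big\{1,\frac{\log n}{n}\log K\Big\}\leq\omega_n(K)\leq C\min\Big\{1,\frac{\log n}{n}\log K\Big\}.$$
Moreover, if $\log K\leq\eps_0(n-1)$, then for every $K$-quasiconformal $f:\B\to\R^n$ there is a M\"obius transformation $T$ with
\begin{equation}\label{eq:main}
|T(f(x))-x|\leq C\,\frac{\log n}{n}\log K\quad\text{for all }x\in\B.
\end{equation}
\end{thm}

Compared with Theorem \ref{thm:A}, this gives three new pieces of information.
\begin{enumerate}
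\item The best constant $C(n)$ has order $(\log n)/n$. In particular it tends to zero.
\item The threshold $K(n)$ can be taken exponentially large in $n$.
\item $K_n$-quasiconformal mappings become M\"obius as $n\to\infty$, in the sense that $\omega_n(K_n)\to0$, exactly when $\log K_n=o(n/\log n)$.
\end{enumerate}

The upper bound comes from a statement in which the dimension enters only through $K^{1/(n-1)}$.

\begin{defn}
Let $B$ be a ball of radius $r$ in $\R^n$. A continuous injection $F:B\to\R^n$ is \emph{$\delta$-similar on $B$ with ratio $\lambda>0$} if
$$\big||F(x)-F(y)|-\lambda|x-y|\big|\leq\delta\lambda r\quad\text{for all }x,y\in B.$$
The \emph{M\"obius defect} $\mu(f,B)$ is the infimum of those $\delta$ for which $T\circ f$ is $\delta$-similar on $B$ for some M\"obius transformation $T$.
\end{defn}

\begin{thm}\label{thm:free}
There are absolute constants $C,\eps_0>0$ with the following property. Let $f:\B\to\R^n$ be $K$-quasiconformal, and suppose that
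$$\eps:=\frac{\log K}{n-1}\leq\eps_0.$$
Then there is one M\"obius transformation $T$ such that $T\circ f$ is $C\eps$-similar on every ball contained in $\B$.
\end{thm}

The order $\eps$ is optimal. Indeed, the linear map $\operatorname{diag}(e^{\eps},1,\dots,1)$ is $K$-quasiconformal, and it changes a cross ratio of the vertices of a square by the factor $e^{2\eps}$.

Our last result covers the domains in Reshetnyak's theorem. A domain $\Omega\subsetneq\R^n$ is \emph{$\alpha$-John with center $x_0$}, where $\alpha\geq1$, if each $x\in\Omega$ is joined to $x_0$ by a curve $\Gamma$, parametrized by arc length from $\Gamma(0)=x$, with $\dist(\Gamma(s),\partial\Omega)\geq s/\alpha$.

\begin{thm}\label{thm:John}
For each $\alpha\geq1$ there are $c_\alpha,C_\alpha>0$, independent of $n$, with the following property. Let $\Omega$ be $\alpha$-John with center $x_0$, let $f:\Omega\to\R^n$ be $K$-quasiconformal, and suppose that $\Delta:=\frac{\log n}{n}\log K\leq c_\alpha$. Then some M\"obius transformation $T$ satisfies
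$$|T(f(x))-x|\leq C_\alpha\,\Delta\,\dist(x_0,\partial\Omega)\quad\text{for all }x\in\Omega.$$
\end{thm}

We use no compactness argument, so the constants can be computed, although we have not evaluated them. We treat only injective mappings.

\subsection{Outline of the proof}
As in the work of F. John \cite{Jo} and Reshetnyak, we take the largest defect $\delta$ over a family of balls and prove
\begin{equation}\label{eq:star}
\delta\leq C\eps+\tfrac12\delta.\tag{$*$}
\end{equation}
The usual way to do this is to linearize about a M\"obius transformation. That is not available uniformly in $n$, because a $\delta$-similar mapping may be at distance $\delta\log n$ from all of them.

We therefore linearize only on $3$-dimensional subspaces. Quasiconformality says nothing directly about a fixed subspace, so we first turn it into an estimate for distances. Averaging over small $n$-dimensional balls bounds $|F(x)-F(y)|$ from above by the integral along $[x,y]$ of a volume ratio of $F$. The same estimate for $F^{-1}$ gives a lower bound, in terms of a volume ratio of $F^{-1}$. The main point is that these two ratios are reciprocal up to an error smaller than first order, uniformly in $n$ (Lemma \ref{lem:volume}). Thus $F$ changes lengths, to first order, by a conformal factor. The linear form of Liouville's theorem in $\R^3$ forces that factor to be almost affine, and one inversion removes it.

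This proves \eqref{eq:star} provided that $\delta$ is already small. The initial smallness is Theorem \ref{thm:start}. Its proof selects a scale at which the volume ratios of $f$ and $f^{-1}$ are both stationary, and then uses concentration of measure.

\smallskip
\textbf{Structure.} Section \ref{sec:pre} contains the example giving the lower bound, and the elementary tools. In Section \ref{sec:improve} we prove the improvement estimate and state Theorem \ref{thm:start}. The main results follow in Section \ref{sec:proofs}. Section \ref{sec:start} proves Theorem \ref{thm:start}.

\smallskip
\textbf{Notations.} Balls $B(x,r)$ are open, $tB$ is the concentric dilate of $B$, and $\Sp=\partial\B$. The Lebesgue measure of $A$ is $|A|$. We write $\E_A$ for the mean over $A$, and $\E_\Sp$ for the mean over the sphere. Parentheses are often dropped, as in $Fx$.

\section{Preliminaries}\label{sec:pre}

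\subsection{Constants and M\"obius transformations}
The letters $c$ and $C$, and the constants implied by $O(\cdot)$, are absolute and may change from line to line. ``Small'' means smaller than a suitable absolute constant. Throughout, $\eps=(\log K)/(n-1)$ and
$$m_n=\E_\B|x|=\frac n{n+1}\geq\frac34.$$

For a M\"obius transformation $M$, let $|M'|$ be its conformal factor. We have
\begin{equation}\label{eq:mob}
|My-Mz|^2=|M'(y)|\,|M'(z)|\,|y-z|^2.
\end{equation}
Unless $M$ is a similarity, it is a similarity composed with an inversion about the pole $M^{-1}(\infty)$, and $|M'(y)|$ is proportional to $|y-M^{-1}(\infty)|^{-2}$. Put
$$b(M,y)=\big|\nabla\log|M'|(y)\big|=\frac2{|y-M^{-1}(\infty)|}.$$
Suppose that $k=r\,b(M,y)$ is small, and let $S$ be the similarity tangent to $M$ at $y$. Differentiating the inversion twice gives
\begin{equation}\label{eq:taylor}
|M'|=(1+O(k))|M'(y)|,\qquad |M-S|\leq Ckr|M'(y)|\quad\text{on }B(y,2r).
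\end{equation}

\subsection{A product of spirals}
The following construction is the one used by E. Matou\v{s}kov\'a \cite{Ma} for approximation by isometries; see also \cite{Ka}. We check that M\"obius transformations do no better.

\begin{exam}\label{ex}
Let $m=\lfloor n/2\rfloor$ and write $\R^n=\mathbb{C}^m\times\R^{n-2m}$. For $0<t\leq1/\log(2\sqrt m)$, define
$$f(z_1,\dots,z_m,s)=\big(z_1e^{it\log|z_1|},\dots,z_me^{it\log|z_m|},s\big).$$
Then $f$ is $e^{nt/2}$-quasiconformal, and every M\"obius transformation $T$ satisfies
$$d:=\sup_\B d_S(Tfx,x)\geq c\,t\log n.$$
\end{exam}

\begin{proof}
The singular values of the planar spiral are $\lambda^{\pm1}$, where $\lambda-\lambda^{-1}=t$. Hence $f$ is $\lambda$-bi-Lipschitz with Jacobian $1$, and $\lambda^n\leq e^{nt/2}$.

We may assume that $d$ is small, so that $|Tfx-x|\leq Cd$ on $\B$. The map $f$ is odd, preserves norms and maps $\B$ onto $\B$. Hence, for $|y|=1/2$,
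$$|Ty-T(-y)|=1+O(d),\qquad |Ty-T0|=\tfrac12+O(d).$$
By \eqref{eq:mob}, $|T'|=1+O(d)$ at $0$ and on the sphere $|y|=1/2$. So $b(T,0)\leq Cd$, and \eqref{eq:taylor} gives an orthogonal map $U$ with $|f-U|\leq Cd$ on $\B$.

Let $e_1,\dots,e_m$ be the standard basis of $\mathbb{C}^m$. The map $f$ multiplies each $e_j/2$ by $\zeta=e^{-it\log2}$. It multiplies each of the points $(4\sqrt m)^{-1}\sum_j\pm e_j$ by $\zeta'=e^{-it\log(4\sqrt m)}$. Averaging over the signs, we get
$$|Ue_j-\zeta e_j|\leq Cd,\qquad \frac1m\sum_j|Ue_j-\zeta'e_j|^2\leq Cd^2.$$
Thus $Cd\geq|\zeta-\zeta'|\geq c\,t\log(2\sqrt m)$, as required.
\end{proof}

\subsection{Almost similar mappings}
The first lemma is a standard argument for approximate isometries, going back to D. H. Hyers and S. M. Ulam \cite{HU}.

\begin{lem}\label{lem:basic}
Let $F$ be $\delta$-similar on $\B$ with ratio $1$, where $\delta$ is small and $F0=0$.
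\begin{enumerate}
\item If $B(x,t)\subset\B$, then $F(B(x,t))\supset B(Fx,t-\delta)$.
\item $\ip{Fx}{Fy}=\ip xy+O(\delta)$ for $x,y\in\B$.
\item If $x_i\in\B$ and $\sum c_ix_i=0$, then $|\sum c_iFx_i|\leq C\delta\sum|c_i|$.
\end{enumerate}
\end{lem}

\begin{proof}
For $t'<t$, the set $F(B(x,t'))$ is open by invariance of domain. Its boundary is at distance at least $t'-\delta$ from $Fx$. This gives (1), and polarization gives (2).

By (2), $|\ip{\sum c_iFx_i}{Fz}|\leq C\delta\sum|c_i|$ for all $z\in\B$. By (1), the points $Fz$ cover $\frac12\B$. This gives (3).
\end{proof}

For an oriented segment $I=[y,x]$, put $D(I)=(Fx-Fy)/|x-y|$. Suppose that $F$ is $\delta$-similar on a ball of radius $r$, and that $I,I'$ are segments in this ball with the same direction and with lengths at least $r/200$. Lemma \ref{lem:basic}(3) gives
\begin{equation}\label{eq:parallel}
|D(I)-D(I')|\leq C\delta\min\{|D(I)|,|D(I')|\}.
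\end{equation}

\begin{lem}\label{lem:whole}
Let $\delta$ be small, and let $F:B\to\R^n$ be a continuous injection that is $\delta$-similar on each ball $B'$ with $4B'\subset B$. Then $F$ is $C\delta$-similar on $B$.
\end{lem}

\begin{proof}
Assume that $B=\B$, that $F0=0$, and that the ratio on $\frac14\B$ is $1$. Fix $e\in\Sp$. Put $t_j=1-(7/8)^j$ and $I_j=[t_je,t_{j+1}e]$. Both $I_j$ and $I_{j+1}$ lie in $B(t_je,(1-t_j)/4)$, so \eqref{eq:parallel} gives
$$|D(I_j)-D(I_0)|\leq 2\big((1+C\delta)^j-1\big).$$
Add the increments of $F$ along the ray, using Lemma \ref{lem:basic}(3) on the last, incomplete segment. For $0\leq t<1$ this yields
$$|F(te)-tD(I_0)|\leq C\sum_{j\geq0}(7/8)^j\big((1+C\delta)^{j+1}-1\big)\leq C\delta.$$
Also $tD(I_0)=8F(te/8)+O(\delta)$. Hence $Fx=8F(x/8)+O(\delta)$ on $\B$, and the claim follows from the hypothesis on $\frac14\B$.
\end{proof}

\begin{lem}\label{lem:zyg}
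Let $\delta$ be small. Suppose that $F$ is $\delta$-similar on every ball in $B(0,100)$, with ratio $1$ on $B(0,100)$, and that $F0=0$. Let $x,y\in B(0,50)$ and write $x-y=\ell e$, where $\ell>0$ and $e\in\Sp$. Then
\begin{equation}\label{eq:zyg}
|Fx-Fy-\ell Fe|\leq\ell\big((200/\ell)^{C\delta}-1\big)\leq C\delta\sqrt\ell.
\end{equation}
\end{lem}

\begin{proof}
Double the segment $[y,x]$ repeatedly about its midpoint until its length is at least $1$. Then compare it with $[0,e]$. This uses \eqref{eq:parallel} at most $C\log(200/\ell)$ times, and $|Fe|\leq2$. The first inequality follows. For the second, use $u^a-1\leq a\,u^a\log u$ with $u=200/\ell$ and $a=C\delta\leq1/4$.
\end{proof}

\subsection{Gluing M\"obius normalizations}

\begin{lem}\label{lem:pole}
Let $F$ be $\delta$-similar on $B=B(x,r)$ with ratio $1$, where $\delta$ is small. Let $M$ be M\"obius, and put $k=r\,b(M,Fx)$.
\begin{enumerate}
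\item If $k$ is small, then $MF$ is $C(\delta+k)$-similar on $B$.
\item If $MF$ is $\delta$-similar on $B$ with ratio $1$, then $k\leq C\delta$ and $|M'(Fx)|=1+O(\delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{eq:mob} and \eqref{eq:taylor}.

In (2), formula \eqref{eq:mob} gives $|M'(Fz)|\,|M'(Fz')|=1+O(\delta)$ whenever $|z-z'|\geq r/4$. Each $z\in\frac12B$ is a vertex of a triangle in $B$ with sides at least $r/4$. Hence $|M'|=1+O(\delta)$ on $F(\frac12B)\supset B(Fx,r/3)$. The pole is therefore at distance at least $cr/\delta$ from $Fx$.
\end{proof}

\begin{lem}\label{lem:chain}
Let $9/10\leq\theta<1$, and let $B_j=B(x_j,r_j)$, $0\leq j\leq N$, be balls with $|x_{j+1}-x_j|\leq r_j/10$. Suppose that $r_{j+1}/r_j=\theta$, except that the last quotient may lie anywhere in $[\theta,1]$. Let $T_j$ be M\"obius transformations such that $F_j=T_jf$ is $\delta$-similar on $B_j$ with ratio $1$. Put $M_j=T_0T_j^{-1}$. If $\delta\leq c(1-\theta)^2$, then
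$$k_j:=r_j\,b(M_j,F_jx_j)\leq\frac{C\delta}{1-\theta}\quad\text{for all }j.$$
\end{lem}

\begin{proof}
Write $M_{j+1}=M_jP$, so that $F_j=PF_{j+1}$. Apply Lemma \ref{lem:pole}(2) on the ball $B(x_{j+1},r_j/2)\subset B_j\cap B_{j+1}$. At $y=F_{j+1}x_{j+1}$ it gives $|P'(y)|\leq1+C\delta$ and $b(P,y)\leq C\delta/r_j$. By the chain rule,
$$b(M_{j+1},y)\leq|P'(y)|\,b(M_j,F_jx_{j+1})+b(P,y).$$
Since $2/b(M_j,\cdot)$ is the distance to the pole and $|F_jx_{j+1}-F_jx_j|\leq r_j$, we obtain
$$k_{j+1}\leq\frac{r_{j+1}}{r_j}\,\frac{(1+C\delta)k_j}{1-k_j}+C\delta\qquad\text{if }k_j<1.$$
Fix this value of $C$. As long as $k_j\leq2C\delta/(1-\theta)$, our assumption on $\delta$ makes $\theta(1+C\delta)/(1-k_j)\leq(1+\theta)/2$. Since $k_0=0$, that bound persists by induction for $j<N$. The last step costs a bounded factor.
\end{proof}

\begin{prop}\label{prop:glue}
There are absolute constants $\delta_0>0$ and $C_0\geq1$ with the following property. Let $f:B\to\R^n$ be a continuous injection such that $\mu(f,B')<\delta\leq\delta_0$ whenever $4B'\subset B$. Then, for some M\"obius transformation $T$, the map $Tf$ is $C_0\delta$-similar on every ball contained in $B$.
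\end{prop}

\begin{proof}
Let $B=\B$ and $B_0=\frac14\B$. Choose $T=T_0$ so that $Tf$ is $\delta$-similar on $B_0$ with ratio $1$. Let $B'=B(x,r)\neq B_0$ satisfy $4B'\subset\B$, that is, $|x|\leq1-4r$. Put
$$r_j=\max\{r,\tfrac14(0.99)^j\},\qquad x_j=\frac{1-4r_j}{1-4r}\,x,$$
and stop when $r_j=r$. Then $4B(x_j,r_j)\subset\B$ and $|x_{j+1}-x_j|\leq r_j/25$. Lemma \ref{lem:chain} and Lemma \ref{lem:pole}(1) show that $Tf$ is $C\delta$-similar on $B'$. Now apply Lemma \ref{lem:whole} to each ball contained in $\B$.
\end{proof}

\subsection{Volume ratios}
For a ball whose closure lies in the domain of $F$, set
$$a_F(x,r)=\Big(\frac{|F(B(x,r))|}{|B(x,r)|}\Big)^{1/n},\qquad F^{(r)}(x)=\E_{B(x,r)}F.$$
The next estimates are the classical arguments of Carleman and Morrey. Their dimension-free use is also the basis of \cite{BC}.

\begin{lem}\label{lem:analytic}
Let $F$ be a $K$-quasiconformal mapping into $\R^n$, with $\eps\leq1/2$. Then
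\begin{enumerate}
\item $\|DF^{(r)}(x)\|\leq e^\eps a_F(x,r)$;
\item $a_F(x,r)\leq(R/r)^\eps a_F(x,R)$ for $r\leq R$;
\item $|F(x)-F^{(r)}(x)|\leq4r\,a_F(x,r)$.
\end{enumerate}
\end{lem}

\begin{proof}
H\"older's inequality gives $\E_{B(x,r)}\|DF\|\leq K^{1/n}a_F(x,r)$, and hence (1).

The conformal capacity of a condenser $(G,A)$ is at least
$$n|\B|\Big(\frac1n\log\frac{|G|}{|A|}\Big)^{1-n};$$
see \cite[Section 2.2]{Mz}. For the image of $(B(x,R),\overline B(x,r))$ it is at most $Kn|\B|(\log(R/r))^{1-n}$. Thus $r\,a_F(x,r)\leq(r/R)^{e^{-\eps}}R\,a_F(x,R)$, which implies (2).

Finally, $|\partial_tF^{(t)}(x)|\leq\E_{B(x,t)}\|DF\|\leq e^\eps(r/t)^\eps a_F(x,r)$. Integration over $0<t<r$ gives (3).
\end{proof}

\subsection{Concentration of measure}
We call a measurable real function $u$ \emph{$(\Lambda,\beta)$-Lipschitz} if $|u(x)-u(y)|\leq\Lambda|x-y|+\beta$.

\begin{lem}\label{lem:conc}
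Let $u$ be $(\Lambda,\beta)$-Lipschitz on $2\B$.
\begin{enumerate}
\item For $\E=\E_\Sp$ or $\E=\E_\B$, and $t>0$,
$$\log\E e^{tu}\leq t\,\E u+t\beta+2t^2\Lambda^2/n.$$
\item Let $0<\gamma\leq1$, and let $\nu$ be a probability measure on $(1+\gamma)\B$ with density at most $e^{\gamma n}/|\B|$. Then
$$\Big|\int u\,d\nu-\E_\B u\Big|\leq11\Lambda\sqrt\gamma+2\beta.$$
\end{enumerate}
\end{lem}

\begin{proof}
A $\Lambda$-Lipschitz function $v$ on the unit sphere of $\R^d$, $d\geq3$, satisfies $\log\E e^{t(v-\E v)}\leq t^2\Lambda^2/(2(d-2))$; see \cite[Chapter 5]{Le}. The uniform measure on $\B$ is the projection of the uniform measure on the sphere of $\R^{n+2}$. Apply these facts to $v(x)=\inf_y(u(y)+\Lambda|x-y|)$, which satisfies $u-\beta\leq v\leq u$. This proves (1).

For (2), put $w(x)=u((1+\gamma)x)$ on $\B$. Jensen's inequality gives
$$\exp\Big(t\int u\,d\nu\Big)\leq e^{2\gamma n}\,\E_\B e^{tw}.$$
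The function $w$ is $(2\Lambda,\beta)$-Lipschitz, and $\E_\B w\leq\E_\B u+\Lambda\gamma+\beta$. Use the estimate in (1) with $t=n\sqrt\gamma/\Lambda$, and then replace $u$ by $-u$.
\end{proof}

\section{Improvement of the M\"obius defect}\label{sec:improve}

\subsection{Main result}
This section proves the following estimate.

\begin{thm}\label{thm:improve}
For each $\tau\in(0,1)$ there is $C_\tau$, independent of $n$, with the following property. Let $F:B(0,100)\to\R^n$ be $K$-quasiconformal with $\eps\leq1/2$. Suppose that $\delta>0$ is small and that $F$ is $\delta$-similar on every ball in $B(0,100)$. Then
$$\mu(F,\B)\leq C_\tau\big(\eps+\delta^{27/26}\big)+\tau\delta.$$
\end{thm}

To apply it we need to know that the defect is small to begin with. This is the content of the next theorem, which we prove in Section \ref{sec:start}.

\begin{thm}\label{thm:start}
For each $\delta>0$ there are $\eps_1,\rho_1\in(0,1/256)$, independent of $n$, such that every $K$-quasiconformal $f:\B\to\R^n$ with $\eps\leq\eps_1$ is $\delta$-similar on $\rho_1\B$.
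\end{thm}

\subsection{Auxiliary lemmas}
In the first lemma the bound $e^{Cn\sigma}$ would be trivial. We need an exponent of $\sigma$ larger than $1$.

\begin{lem}\label{lem:volume}
Let $\sigma>0$ be small, let $H:3\B\to\R^n$ be a continuous injection, and put $Q(x)=|Hx|^2-|x|^2$. Suppose that $|H0|\leq\sigma$ and that, for $x,y\in3\B$,
$$\big||Hx-Hy|-|x-y|\big|\leq\sigma,\qquad|Q(x)-Q(y)|\leq\sigma|x-y|^{1/2}.$$
Then
$$|H(\B)|\,|H^{-1}(\B)|\leq\exp\big(Cn\sigma^{9/8}\big)\,|\B|^2.$$
\end{lem}

\begin{proof}
By Lemma \ref{lem:basic}(1), $G=H^{-1}$ is defined on $2\B$. Both $H$ and $G$ change norms by at most $2\sigma$, so $|Q|\leq C\sigma$.

Put $\Lambda=\sigma^{7/8}$, and for $u\in\Sp$ define
$$q(u)=\min_{u'\in\Sp}\big(Q(u')+\Lambda|u-u'|\big).$$
Then $0\leq Q-q\leq\sigma^2/\Lambda=\sigma^{9/8}$ on $\Sp$. Extend $q$ to $\R^n$ so that it is positively homogeneous of degree one. The extension is $C\Lambda$-Lipschitz, and $q\circ G$ is $(C\Lambda,C\Lambda\sigma)$-Lipschitz. Moreover $Q(x)=q(x)+O(\sigma^{9/8})$ whenever $|x|=1+O(\sigma)$.

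Let $u\in\Sp$ and $t\geq0$. We claim that
\begin{align*}
tu\in G(\B)&\ \Longrightarrow\ t\leq\exp\big(-\tfrac12q(u)+C\sigma^{9/8}\big),\\
tu\in H(\B)&\ \Longrightarrow\ t\leq\exp\big(\tfrac12q(Gu)+C\sigma^{9/8}\big).
\end{align*}
In both cases $t\leq1+2\sigma$, and the right sides are $1+O(\sigma)$. So we need only consider $t=1+O(\sigma)$. The claims then follow from $t^2<1-Q(tu)$ and $t^2<1+Q(G(tu))$, respectively.

Integrate in polar coordinates, and apply Lemma \ref{lem:conc}(1) with exponent $n/2$. Since $\Lambda^2\leq\sigma^{9/8}$, we get
\begin{equation}\label{eq:vol}
\frac1n\log\frac{|H(\B)|\,|G(\B)|}{|\B|^2}\leq\frac12\big(\E_\Sp(q\circ G)-\E_\Sp q\big)+C\sigma^{9/8}.
\end{equation}

It remains to compare the two means. Lemma \ref{lem:basic}(3) for $G$ gives $G(tu)=tGu+O(\sigma)$ for $0\leq t\leq1$. Hence
$$\E_\B(q\circ G)-\E_\B q=m_n\big(\E_\Sp(q\circ G)-\E_\Sp q\big)+O(\Lambda\sigma).$$
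Let $Y$ and $Z$ be independent and uniform in $\B$, and let $\nu$ be the law of $GY+\sqrt\sigma Z$. It is carried by $(1+2\sqrt\sigma)\B$. Its density at $x$ is at most
$$\frac{|H(B(x,\sqrt\sigma))|}{|\B|\,|B(x,\sqrt\sigma)|}\leq\frac{(1+\sqrt\sigma)^n}{|\B|}.$$
Lemma \ref{lem:conc}(2) gives $|\int q\,d\nu-\E_\B q|\leq C\Lambda\sigma^{1/4}$. Clearly also $|\int q\,d\nu-\E_\B(q\circ G)|\leq C\Lambda\sqrt\sigma$. As $\Lambda\sigma^{1/4}=\sigma^{9/8}$, the lemma follows from \eqref{eq:vol}.
\end{proof}

The second lemma is a weak form of the dimension-free Whitney inequality for Euclidean balls \cite{BK}. We prove it by Maurey's sampling argument \cite{Pi}.

\begin{lem}\label{lem:affine}
Let $\psi:\B\to\R$ satisfy, for all $x,y\in\B$,
$$|\psi(x)-\psi(y)|\leq\delta|x-y|+\xi,\qquad\Big|\frac{\psi(x)+\psi(y)}2-\psi\Big(\frac{x+y}2\Big)\Big|\leq\xi.$$
Then for each integer $k\geq1$ there is an affine function within $2\zeta$ of $\psi$ on $\B$, where $\zeta=(k+1)\xi+2^{-k/2}\delta$.
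\end{lem}

\begin{proof}
Let $X$ be a random point of $\B$ with finitely many values and with mean $x$. Let $\overline X$ be the average of $2^k$ independent copies. Averaging in pairs $k$ times gives $|\E\psi(X)-\E\psi(\overline X)|\leq k\xi$. Also $\E|\overline X-x|\leq2^{-k/2}$. Hence $|\E\psi(X)-\psi(x)|\leq\zeta$.

It follows that the concave envelope $\psi^+$ and the convex envelope $\psi^-$ satisfy $\psi^+-2\zeta\leq\psi^-$. By the separation theorem, an affine function lies between these two functions. It then lies between $\psi-2\zeta$ and $\psi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:improve}}
Normalize $F$ as in Lemma \ref{lem:zyg}. Put
$$G=F^{-1},\qquad\kappa=\delta^{1/13},\qquad\eta=\eps+\delta^{27/26},\qquad\varphi(z)=\log a_F(z,\kappa).$$
Note that $\delta\sqrt\kappa=(\delta/\kappa)^{9/8}=\delta^{27/26}$. By Lemma \ref{lem:basic}(1), $G$ is defined on $B(0,10)$, and $|\varphi|\leq C\delta/\kappa$ on $3\B$.

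\medskip\noindent\textbf{Step 1.} \emph{For $x,y\in3\B$ we have}
\begin{equation}\label{eq:length}
|Fx-Fy|=|x-y|+\int_{[y,x]}\varphi\,ds+O(\eta).
\end{equation}

By \eqref{eq:zyg}, second differences of $F$ with step at most $2\kappa$ are $O(\delta\sqrt\kappa)$. Averaging over the step gives $|F-F^{(\kappa)}|\leq C\delta\sqrt\kappa$ on $3\B$.

The same holds for $G$ on $4\B$. To see this, let $w\in4\B$ and $|h|<\kappa$, and let $z$ be the midpoint of $G(w+h)$ and $G(w-h)$. Then $|z-Gw|\leq2\kappa$, and the bound on second differences gives $|Fz-w|\leq C\delta\sqrt\kappa$. Applying \eqref{eq:zyg} to $z$ and $Gw$, we find $|z-Gw|\leq C\delta\sqrt\kappa$. Now average over $h$.

Put $z_t=(1-t)y+tx$ and $w_t=(1-t)Fy+tFx$. Lemma \ref{lem:analytic}(1), for $F$ and for $G$, gives
\begin{align}
|Fx-Fy|&\leq e^\eps|x-y|\int_0^1e^{\varphi(z_t)}\,dt+C\delta\sqrt\kappa,\label{eq:up}\\
|x-y|&\leq e^\eps|Fx-Fy|\int_0^1a_G(w_t,\kappa)\,dt+C\delta\sqrt\kappa.\label{eq:down}
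\end{align}

Fix $t$, and define $H(u)=(F(z_t+\kappa u)-w_t)/\kappa$ on $3\B$. We check that Lemma \ref{lem:volume} applies with $\sigma=C\delta/\kappa$. Lemma \ref{lem:basic}(3) gives $|Fz_t-w_t|\leq C\delta$, so only the condition on $Q$ needs proof. If $u-u'=\ell e$ with $e\in\Sp$, then \eqref{eq:zyg} and Lemma \ref{lem:basic}(2) give
$$Hu-Hu'=\ell Fe+O(\delta\sqrt\ell/\kappa),\qquad\ip{Fe}{Hu+Hu'}=\ip e{u+u'}+O(\delta/\kappa).$$
Hence
$$Q(u)-Q(u')=\ip{Hu-Hu'}{Hu+Hu'}-\ell\ip e{u+u'}=O(\delta\sqrt\ell/\kappa),$$
as required. Since $G(B(w_t,\kappa))\subset B(z_t,3\kappa)$, Lemma \ref{lem:volume} says that
$$a_G(w_t,\kappa)\leq\exp\big(-\varphi(z_t)+C\delta^{27/26}\big).$$
Insert this in \eqref{eq:down}, and expand the exponentials in \eqref{eq:up} and \eqref{eq:down}. The quadratic terms are $O(\delta^2/\kappa^2)=O(\eta)$, so \eqref{eq:length} follows.

\medskip\noindent\textbf{Step 2.} \emph{Let $0<\rho<1$ and $\xi=\eta\rho^{-3}+\delta\sqrt\rho$. On each $3$-dimensional linear subspace $P$ there is an affine function $\psi_P$ such that, for $x,y\in P\cap2\B$,}
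\begin{equation}\label{eq:plane}
|Fx-Fy|=|x-y|\Big(1+\frac{\psi_P(x)+\psi_P(y)}2\Big)+O(\xi).
\end{equation}

Orthonormalize the images under $F$ of an orthonormal basis of $P$. By Lemma \ref{lem:basic}(2) and (3), this gives a linear isometry $U:P\to\R^n$ with $|Ue-Fe|\leq C\delta$ for all unit vectors $e\in P$. By \eqref{eq:zyg}, the map $V=F-U$ satisfies $|Vx-Vy|\leq C\delta|x-y|^{1/2}$ on $P\cap3\B$.

Put $v=U^{T}V$. For vectors $p\neq0$ and $h$ we have
$$0\leq|p+h|-|p|-\frac{\ip ph}{|p|}\leq\frac{|h|^2}{2|p|}.$$
Therefore, writing $x-y=\ell e$,
\begin{equation}\label{eq:lin}
|Fx-Fy|=\ell+\ip{v(x)-v(y)}e+O(\delta^2).
\end{equation}

Fix a unit vector $e\in P$. Write $z\in P\cap3\B$ as $z'+se$ with $z'\perp e$, and set
$$w_e(z)=\ip{v(z)-v(z')}e-\int_0^s\varphi(z'+te)\,dt.$$
By \eqref{eq:length} and \eqref{eq:lin}, $|w_e|\leq C\eta$. As distributions, $\partial_ew_e=\partial_e\ip ve-\varphi$.

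Convolve with a standard mollifier of radius $\rho$ on $P$. Let $\tilde v$ and $\tilde\varphi$ be the results, and put $E_{ij}=\frac12(\partial_i\tilde v_j+\partial_j\tilde v_i)$. Polarization in $e$ gives
\begin{equation}\label{eq:strain}
\|E-\tilde\varphi I\|_{C^2(P\cap2\B)}\leq C\eta\rho^{-3}.
\end{equation}
Every symmetrized gradient satisfies the Saint-Venant identities
$$\partial_k\partial_lE_{ii}+\partial_i^2E_{kl}=\partial_i\partial_kE_{il}+\partial_i\partial_lE_{ik}\qquad\text{(no summation)}.$$
Take $i\notin\{k,l\}$. For $k\neq l$, \eqref{eq:strain} gives $\partial_k\partial_l\tilde\varphi=O(\eta\rho^{-3})$. For $k=l$ it gives $\partial_k^2\tilde\varphi+\partial_i^2\tilde\varphi=O(\eta\rho^{-3})$. There are three indices, so all second derivatives of $\tilde\varphi$ are $O(\eta\rho^{-3})$. This is where the assumption $n\geq3$ is essential.

Let $\psi_P$ be the first Taylor polynomial of $\tilde\varphi$ at $0$. Then $E=\psi_PI+O(\eta\rho^{-3})$. Integrate $\ip{Ee}e$ along $[y,x]$, and use $|v-\tilde v|\leq C\delta\sqrt\rho$ together with \eqref{eq:lin}. This proves \eqref{eq:plane}.

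\medskip\noindent\textbf{Step 3.} \emph{We replace the functions $\psi_P$ by one affine function, and remove it.}

Fix $e_1\in\Sp$, and put $R(x,y)=|Fx-Fy|/|x-y|-1$. For $x\in\B$ choose $e\in\{e_1,-e_1\}$ with $|x-e|\geq1$, and define
$$\psi(x)=2R(x,e)-2R(0,e)+R(e_1,-e_1).$$
Then $|\psi|\leq C\delta$. By \eqref{eq:plane}, $\psi=\psi_P+O(\xi)$ on $P\cap\B$ for each $P$ containing $e_1$. In particular, such a $\psi_P$ is $C(\delta+\xi)$-Lipschitz.

Any two points lie in a $3$-dimensional subspace containing $e_1$. So $\psi$ satisfies the hypotheses of Lemma \ref{lem:affine}, with $C\delta$ and $C\xi$. For each $k\geq1$ we obtain $a\in\R$ and $p\in\R^n$ such that
$$|\psi(x)-a-\ip px|\leq C\zeta,\qquad\zeta=k\xi+2^{-k/2}\delta,$$
and hence
\begin{equation}\label{eq:global}
|Fx-Fy|=|x-y|\big(1+a+\tfrac12\ip p{x+y}\big)+O(\zeta)\quad\text{for }x,y\in\B.
\end{equation}

We claim that $\mu(F,\B)\leq C\zeta$. This is trivial if $\zeta\geq\delta$. Otherwise $|a|+|p|\leq C\delta$. If $p=0$, the claim follows from \eqref{eq:global}. If $p\neq0$, put $p'=|p|F(p/|p|)$, and let $M$ be the inversion in the sphere with center $-2p'/|p'|^2$ and radius $2/|p'|$. By Lemma \ref{lem:basic}(2),
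$$|M'(Fx)|=\big(1+\ip{p'}{Fx}+\tfrac14|p'|^2|Fx|^2\big)^{-1}=1-\ip px+O(\delta^2).$$
Now \eqref{eq:mob} and \eqref{eq:global} give $|MFx-MFy|=(1+a)|x-y|+O(\zeta)$, which proves the claim.

We have shown that
$$\mu(F,\B)\leq Ck\rho^{-3}\eta+C\big(k\sqrt\rho+2^{-k/2}\big)\delta.$$
Choose $k$, and then $\rho$, so that the last term is at most $\tau\delta$. \qed

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:free}]
For $0<\rho\leq1$ define
$$\delta(\rho)=\sup\{\mu(f,B):\rho^{-1}B\subset\B\}.$$
This function is nondecreasing. If $\rho^{-1}B\subset\B$ and $4B'\subset B$, then $4\rho^{-1}B'\subset\B$. So Proposition \ref{prop:glue} gives
\begin{equation}\label{eq:double}
\delta(\rho)\leq C_0\,\delta(\rho/4)\quad\text{whenever }\delta(\rho/4)<\delta_0.
\end{equation}

Put $C_1=2C_0^4$ and $\tau=1/(4C_1)$. Choose an absolute constant $\delta_1>0$ so that $C_1\delta_1<\delta_0$, so that $C_1\delta_1$ is small enough for Theorem \ref{thm:improve}, and so that $C_\tau C_1^{27/26}\delta_1^{1/26}\leq1/4$. Let $\eps_1$ and $\rho_1$ correspond to $\delta_1$ in Theorem \ref{thm:start}, and assume $\eps\leq\eps_1$. Applying that theorem on each ball $\rho_1^{-1}B\subset\B$ gives
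$$\delta_*:=\delta(\rho_1)\leq\delta_1.$$

We claim that $\delta_*\leq2C_\tau\eps$. We may assume that $\delta_*>0$. Let $\rho_1^{-1}B\subset\B$. By \eqref{eq:double}, each ball $B'$ with $4B'\subset100B$ satisfies
$$\mu(f,B')\leq\delta(64\rho_1)\leq C_0^3\delta_*.$$
By Proposition \ref{prop:glue}, some $Tf$ is $C_1\delta_*$-similar on every ball in $100B$. Theorem \ref{thm:improve} now gives
$$\mu(f,B)\leq C_\tau\eps+C_\tau(C_1\delta_*)^{27/26}+\tau C_1\delta_*\leq C_\tau\eps+\tfrac12\delta_*.$$
Taking the supremum over $B$ proves the claim.

The number $\rho_1$ is absolute. So, if $\eps_0$ is small enough, a bounded number of applications of \eqref{eq:double} gives $\delta(1/4)<C\eps\leq\delta_0$. Proposition \ref{prop:glue} on $\B$ completes the proof.
\end{proof}

For bi-Lipschitz mappings, the factor $\log n$ in the next proof is a theorem of N. J. Kalton \cite{Ka}. Our mappings need not be Lipschitz, so we argue directly.

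\begin{proof}[Proof of Theorem \ref{thm:main}]
For the lower bound, use Example \ref{ex} with
$$t=\min\Big\{\frac{2\log K}n,\frac1{\log(2\sqrt m)}\Big\}.$$
The upper bound for $\omega_n(K)$ is trivial when $\eps>\eps_0$, so it remains to prove \eqref{eq:main}.

By Theorem \ref{thm:free} and rescaling, we may consider a map $F$ as in Lemma \ref{lem:zyg}, with $\delta=C\eps$. We must find an orthogonal map within $C\delta\log n$ of $F$ on $B(0,100)$. Since $|F|\leq C$, we may assume that $\delta\log n$ is small.

Let $A=\E_\B DF$ and fix $e\in\Sp$. For $x\in\B$, let $\ell(x)$ be the length of the chord of $\B$ through $x$ in the direction $e$. Integrate $\partial_eF$ along these chords. By \eqref{eq:zyg} and Jensen's inequality,
$$|Ae-Fe|\leq\E_\B(200/\ell)^{C\delta}-1\leq\big(\E_\B(200/\ell)\big)^{C\delta}-1.$$
The number $\E_\B(1/\ell)$ is the $(n-1)$-volume of $\B\cap e^\perp$ divided by $|\B|$. It is at most $n/2$, because $\B$ contains the double cone over $\B\cap e^\perp$. Hence $|Ae-Fe|\leq C\delta\log n$.

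By Lemma \ref{lem:basic}(3), $F(te)=tFe+O(\delta)$ for $0\leq t<100$. So $|F-A|\leq C\delta\log n$ on $B(0,100)$. Also $|Ae|=1+O(\delta\log n)$ for all $e\in\Sp$. Thus the orthogonal factor in the polar decomposition of $A$ is within $C\delta\log n$ of $A$, and it is the required map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:John}]
By \eqref{eq:main}, each ball $B(y,r)\subset\Omega$ has a M\"obius transformation $T$ with $|Tf-\mathrm{id}|\leq C\Delta r$ on that ball. Put $d=\dist(x_0,\partial\Omega)$. Let $T_0$ be such a transformation for $B(x_0,d)$, and put $F=T_0f$.

Let $x\in\Omega\setminus B(x_0,d)$, and let $\Gamma:[0,\ell]\to\Omega$ be a John curve from $x$ to $x_0$. Then $d\leq\ell\leq\alpha d$. Set
$$\theta=1-\frac1{10\alpha},\qquad x_j=\Gamma(\theta^j\ell),\qquad r_j=\frac{\theta^j\ell}\alpha.$$
For $j\geq1$ choose $T_j$ as above for $B_j=B(x_j,r_j)\subset\Omega$. Lemma \ref{lem:chain} applies with $\delta=C\alpha\Delta$. Together with \eqref{eq:taylor}, it gives similarities $S_j$ with ratios $\lambda_j$ such that $S_0=\mathrm{id}$ and
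$$|F-S_j|\leq C_\alpha\Delta\lambda_jr_j\quad\text{on }B_j.$$

Comparing consecutive similarities on $B(x_{j+1},r_j/2)$, we get $\|DS_{j+1}-DS_j\|\leq C_\alpha\Delta\lambda_j$. Hence $\|DS_j-I\|\leq(1+C_\alpha\Delta)^j-1$. Since $x_j\to x$, summing the increments of $F-\mathrm{id}$ along the sequence gives
$$|Fx-x|\leq C\Delta d+C\sum_{j\geq0}r_j\big((1+C_\alpha\Delta)^{j+1}-1\big).$$
This is at most $C_\alpha\Delta d$ when $\Delta\leq c_\alpha$.
\end{proof}

\section{Proof of Theorem \ref{thm:start}}\label{sec:start}

Let $\gamma>0$ be small. We shall find $\eps_1$ and $\rho_1$, depending only on $\gamma$, such that $f$ is $C\sqrt\gamma$-similar on $\rho_1\B$.

\subsection{Preparation for the proof}
Assume that $f0=0$. Put $g=f^{-1}$ and
$$A(r)=a_f(0,r),\qquad s(r)=rA(r),\qquad A^*(r)=a_g(0,s(r)).$$
The function $s$ is increasing, and $|B(0,s(r))|=|f(B(0,r))|$. So $s(r)$ lies between the minimum and the maximum of $|f|$ on the sphere $|x|=r$.

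Let $\vartheta=1/(4A_0^2)$ and $r_0=\vartheta/4$. For $r\leq r'\leq r_0$, Theorem \ref{thm:B} gives
$$f(B(0,\vartheta r))\subset B(0,s(r)),\qquad\overline B(0,s(r))\subset f(B(0,r/\vartheta)),$$
and also $s(r')/s(r)\leq A_0(r'/r)^2$. In particular $A^*(r)$ is defined, and
\begin{equation}\label{eq:product}
P(r):=A(r)A^*(r)=\Big(\frac{|g(B(0,s(r)))|}{|B(0,r)|}\Big)^{1/n}\in[\vartheta,\vartheta^{-1}].
\end{equation}

Fix an integer $N>2\gamma^{-1}\log(1/\vartheta)$. Put $r_j=\gamma^{2j}r_0$ and $\rho_1=r_N$. Choose $\eps_1\leq\gamma$ with
$$(A_0\gamma^{-4N})^{\eps_1}\leq e^\gamma.$$
Lemma \ref{lem:analytic}(2), applied to $f$ and to $g$, then gives
\begin{equation}\label{eq:mono}
A(r)\leq e^\gamma A(r'),\qquad A^*(r)\leq e^\gamma A^*(r')\qquad(r_N\leq r\leq r'\leq r_0).
\end{equation}

\subsection{A stationary scale}
By \eqref{eq:product} and the choice of $N$, there is $j<N$ with $P(r_j)\leq e^\gamma P(r_{j+1})$. In view of \eqref{eq:mono}, each of $A$ and $A^*$ varies by a factor at most $e^{4\gamma}$ on $[r_{j+1},r_j]$.

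Dilate the source and the target so that this interval becomes $[\gamma,1/\gamma]$ and $A(1)=1$. We keep the same notation. Put $\Pi=a_g(0,1)=P(1)\in[\vartheta,\vartheta^{-1}]$. Then
\begin{equation}\label{eq:flat}
A(r)=e^{O(\gamma)},\qquad A^*(r)=e^{O(\gamma)}\Pi\qquad(\gamma\leq r\leq1/\gamma).
\end{equation}
The original ball $\rho_1\B$ has become $\rho\B$, where $\gamma^{2N-1}\leq\rho\leq\gamma$.

Let $t_0=\gamma^{2N}$, $|z|\leq3$ and $t_0\leq t\leq1$. Use Lemma \ref{lem:analytic}(2) to compare $B(z,t)$ with $B(z,R-3)\subset B(0,R)$. Take $R=1/\gamma$ for $f$, and $R=s(1/\gamma)$ for $g$. By \eqref{eq:flat},
\begin{equation}\label{eq:local}
a_f(z,t)\leq e^{C\gamma},\qquad a_g(z,t)\leq e^{C\gamma}\Pi.
\end{equation}
Parts (1) and (3) of Lemma \ref{lem:analytic}, with radius $t_0$, now give, for $x,y\in3\B$,
\begin{equation}\label{eq:lip}
|fx-fy|\leq e^{C\gamma}|x-y|+Ct_0,\qquad|gx-gy|\leq e^{C\gamma}\Pi|x-y|+Ct_0.
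\end{equation}

\subsection{Completion of the proof}
Since $t_0\leq\gamma\rho$, the inequalities \eqref{eq:lip} prove the theorem once we know that
\begin{equation}\label{eq:Pi}
\Pi\leq1+C\sqrt\gamma.
\end{equation}
We prove this by estimating $\E_\B|g|$ in two ways.

First let $\nu_1$ be the uniform probability measure on $f(\B)$. Its density is $1/|\B|$, and by \eqref{eq:lip} it is carried by $(1+C\gamma)\B$. For $\gamma\leq r\leq1$, \eqref{eq:flat} gives
$$\nu_1\{|g|<r\}=(rA(r))^n\geq(e^{-C\gamma}r)^n.$$
As $|g|<1$ on $f(\B)$, it follows that
$$\int|g|\,d\nu_1\leq\gamma+\int_0^{e^{C\gamma}}\big(1-(e^{-C\gamma}r)^n\big)\,dr\leq m_n+C\gamma.$$

Next let $X$ be uniform in $g(\B)$, let $Z$ be independent of $X$ and uniform in $\B$, and let $\nu_2$ be the law of $fX+\gamma Z$. It is carried by $(1+\gamma)\B$. By \eqref{eq:local}, its density at $y$ is at most
$$\frac{|g(B(y,\gamma))|}{|g(\B)|\,|B(y,\gamma)|}=\frac{a_g(y,\gamma)^n}{\Pi^n|\B|}\leq\frac{e^{C\gamma n}}{|\B|}.$$
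Among sets of volume $\Pi^n|\B|$, the centered ball has the least mean norm. Thus $\E|X|\geq\Pi m_n$, and \eqref{eq:lip} gives
$$\int|g|\,d\nu_2\geq\Pi m_n-C\gamma.$$

The function $|g|$ is $(C,C\gamma)$-Lipschitz on $2\B$. By Lemma \ref{lem:conc}(2), both integrals are within $C\sqrt\gamma$ of $\E_\B|g|$. Hence $\Pi m_n\leq m_n+C\sqrt\gamma$. Since $m_n\geq3/4$, this proves \eqref{eq:Pi}, and with it Theorem \ref{thm:start}. \qed

\end{document}
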